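\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\,\mathrm{d}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\TV}{\mathrm{TV}}

\title[Relative entropy for Nash equilibria with common noise]{Quantitative relative entropy estimates for closed-loop Nash equilibria with common noise}
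\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quantitative conditional propagation of chaos for all closed-loop Nash equilibria of monotone stochastic differential games with bounded actions, idiosyncratic noise and common noise. The relative entropy per player with respect to the mean field equilibrium is controlled by the error in the law of large numbers for independent samples. The total entropy is bounded uniformly in the number \(N\) of players for bounded measurable interaction kernels and for the three-dimensional Coulomb potential, and this order is optimal. For local couplings of range \(r\to0\) we obtain convergence in the whole regime \(Nr^d\to\infty\). The master equation is not used. The main tool is a rejection procedure that extracts from any strategy profile an exactly independent sample of the mean field equilibrium.
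\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is conditional propagation of chaos for the controlled particle system
\begin{equation}\label{eq:system}
\Id X^i_t=\alpha^i_t\Id t+\sigma(t,X^i_t)\Id B^i_t+\nu(t,X^i_t)\Id W_t,\qquad i=1,\dots,N,
\end{equation}
with independent idiosyncratic Brownian motions \(B^i\) and a common Brownian motion \(W\). Particle \(i\) is a player who chooses the drift \(\alpha^i\) in a compact convex set so as to minimize
\begin{equation*}
\E\Big[\int_0^TL(t,X^i_t,\alpha^i_t)\Id t+F(X^i,\mu^N)\Big],\qquad \mu^N=\frac1N\sum_{j=1}^N\delta_{X^j}.
\end{equation*}
Strategies are closed-loop: each player observes all trajectories and may react to them in any way. The cost \(L\) is uniformly convex in the action, and the coupling \(F\) is monotone in the sense of Lasry and Lions~\cite{LL}. Section~\ref{sec:setting} contains the precise assumptions.

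When the drift is prescribed and equal to \(-k*\mu^N_t\) with \(k\in L^2\cap L^\infty\), Nikolaev~\cite{Nik} extended the relative entropy method of Jabin and Wang~\cite{JW} to common noise and proved
\begin{equation}\label{eq:goal}
\E\sup_{t\le T}\cH(\rho^N_t\,|\,\rho_t^{\otimes N})\le C.
\end{equation}
Here \(\rho^N\) and \(\rho\) are the conditional laws, given \(W\), of the particle system and of its limit. A principal motivation for such systems is the theory of mean field games~\cite{LL,HMC,CD}. In a game, however, the drift is not given. It is a functional of all \(N\) trajectories, known only through an optimality property, and it need not be a function of the empirical measure. Whether equilibria nevertheless approach the mean field equilibrium, and how fast, is the \emph{convergence problem}. The rates known to us rest on regularity of the master equation or of the \(N\)-player system, and therefore on regular couplings. We show that monotonicity alone suffices.

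\subsection{Our contribution}
Our main result, Theorem~\ref{thm:main}, concerns an arbitrary bounded measurable monotone coupling. Every closed-loop \(\epsilon\)-Nash equilibrium, symmetric or not, satisfies on path space
\begin{equation}\label{eq:intro}
\frac1N\,\E\,\cH(\rho^N\,|\,\rho^{\otimes N})\le C\Big(\epsilon+\frac1N+\sup_{n\ge N/C}e(n)\Big).
\end{equation}
The number \(e(n)\), defined in \eqref{eq:e}, measures the error made in \(F\) when \(\rho\) is replaced by \(n\) independent samples. No regularity of \(F\) enters the proof. For bounded measurable interaction kernels, and for couplings with two bounded derivatives in the measure, \(e(n)=O(1/n)\). Thus \eqref{eq:goal} holds for exact equilibria.

Secondly, we treat couplings that are not continuous on probability measures. For a local coupling \(f(x,\rho_t(x))\), approximated in the \(N\)-player game at range \(r\), Theorem~\ref{thm:local} gives
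\[
\frac1N\,\E\,\cH(\rho^N\,|\,\rho^{\otimes N})\le C\Big(\epsilon+r^2+\frac1{Nr^d}\Big).
\]
This covers every range that is small, but large compared with the distance between neighbouring players. Theorem~\ref{thm:riesz} gives an algebraic rate for every Riesz potential \(|z|^{-s}\), \(0<s<d\), without cutoff. It yields \eqref{eq:goal} when \(s<d/2\), and so for the Coulomb potential in \(\R^3\). For these couplings we also prove existence and uniqueness of the mean field equilibrium.

The appendix shows that the order in \eqref{eq:goal} is optimal. It also identifies how much idiosyncratic noise is needed: if \(\sigma\sigma^{\mathrm T}=\delta_NI\), approximate equilibria converge when \(\delta_N\log N\to\infty\), and may fail to do so when \(\delta_N\log N\to0\).

The difficulty with closed-loop strategies is that the others react when a player deviates. Let \(\zeta^i\) be the likelihood ratio produced when player \(i\) switches to the mean field strategy. It accounts for all these reactions exactly. The equilibrium property bounds the entropy by the coupling at \(\mu^N\) tested against \(\tilde\mu-\mu^N\), where \(\tilde\mu=N^{-1}\sum_i\zeta^i\delta_{X^i}\). By monotonicity we may evaluate the coupling at \(\tilde\mu\) instead of \(\mu^N\), and \(\tilde\mu\) obeys a law of large numbers whatever the strategies are. In fact, after a truncation, keeping each player with probability proportional to \(\zeta^i\) produces a conditionally i.i.d.\ sample from \(\rho\) (Lemma~\ref{lem:sample}).

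We do not treat unbounded actions or non-monotone games. Nor do we recover the finer results that are available for smooth data, such as the \(O(1/N)\) error for value functions or the central limit theorem.

\subsection{Related literature}
For uncontrolled systems, entropy bounds are developed in \cite{JW,Lac23} and, with common noise, in \cite{Nik}. Recent extensions cover multiplicative noise~\cite{JM} and singular kinetic interactions~\cite{HZZ}. All of them use the explicit form of the drift.

Cardaliaguet, Delarue, Lasry and Lions~\cite{CDLL} solved the convergence problem for the Markovian equilibrium, with smooth monotone couplings, a Lipschitz Hamiltonian and additive common noise. They construct a classical solution of the master equation; see also \cite{CD}. Delarue, Lacker and Ramanan~\cite{DLR1,DLR2} deduced fluctuation and concentration results from such a solution, and in that smooth setting a bounded entropy can be read off from their estimates. Mou and Zhang~\cite{MZ} weakened the smoothness required of the data. Possama\"{\i} and Tangpi~\cite{PT} and Cirant, Jackson and Redaelli~\cite{CJR} obtain rates without the master equation, under regularity and structural conditions on the costs. For local couplings the closest result is that of Cardaliaguet~\cite{Car}, who treats the Markovian equilibrium without common noise when the range shrinks sufficiently slowly.

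Lacker~\cite{Lac20} proved by compactness that limits of closed-loop equilibria are weak mean field equilibria. Common noise was added by Lacker and Le Flem~\cite{LLF} and by Djete~\cite{Dje}. These results need no monotonicity, but they assume continuous couplings and give no rate. The weighted measure \(\tilde\mu\) is taken from \cite{Lac20}. The underlying principle, that few players can be influential when actions are observed with noise, appears in \cite{FLP}. What we add is the exact sampling lemma and its combination with monotonicity and entropy. To our knowledge, \eqref{eq:intro} and Theorems~\ref{thm:local} and~\ref{thm:riesz} are new. This comparison rests on the works on games cited here, the latest of which date from 2025.

We use the weak formulation of \cite{CL}. Equilibria with common noise for continuous couplings were constructed in \cite{CDL}. Our existence proof combines the convexity of Girsanov densities~\cite{Ben} with Minty's method~\cite{Min}, which was applied to mean field games in \cite{FG}.

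\smallskip
\noindent\textbf{Organization of the paper:}
Section~\ref{sec:setting} defines the games. The mean field game is solved in Section~\ref{sec:wp}. Section~\ref{sec:bounded} proves the entropy estimate for bounded couplings, and Section~\ref{sec:singular} treats local and singular ones. Conditional propagation of chaos is deduced in Section~\ref{sec:chaos}.

\section{Setting}\label{sec:setting}

\subsection{Probability setting}
Fix \(T>0\) and \(N\ge2\), and let \(E=C([0,T];\R^d)\). Let \((\Omega,\cF,(\cF_t)_{t\le T},\P^0)\) satisfy the usual conditions, with \(\cF=\cF_T\). It carries a standard \((\cF_t)\)-Brownian motion \((B^1,\dots,B^N,W)\), with each \(B^i\) of dimension \(d\), and i.i.d.\ \(\cF_0\)-measurable initial positions \(\xi^i\) of law \(\rho_0\). The filtration may contain further randomness. Let \(X^i\) be the strong solution of
\begin{equation}\label{eq:driftless}
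\Id X^i_t=\sigma(t,X^i_t)\Id B^i_t+\nu(t,X^i_t)\Id W_t,\qquad X^i_0=\xi^i.
\end{equation}
A \emph{control} is a progressively measurable process with values in the action set \(A\), and a \emph{profile} \(\ba=(\alpha^1,\dots,\alpha^N)\) is a vector of controls. Writing \(\cE\) for the stochastic exponential at time \(T\), we put
\[
\theta^i_t=\sigma(t,X^i_t)^{-1}\alpha^i_t,\qquad
\P^{\ba}=\prod_{i=1}^N\cE\Big(\int\theta^i\cdot\Id B^i\Big)\,\P^0 .
\]
By Girsanov's theorem, \eqref{eq:system} holds under \(\P^{\ba}\) with the Brownian motions \(B^{i,\ba}=B^i-\int\theta^i\Id t\) and \(W\). When one player changes control, the other controls remain the same functions of the trajectories. This is the closed-loop information structure.

\subsection{Basic definitions}
We write \(\langle\varphi,\mu\rangle=\int\varphi\Id\mu\), and \(\mu_t\) for the time marginal of a measure \(\mu\) on \(E\). The total variation norm \(\|\cdot\|_{\TV}\) is the total mass of the variation. The relative entropy is \(\cH(\mu|\mu')=\int\log(\mathrm d\mu/\mathrm d\mu')\Id\mu\) if \(\mu\ll\mu'\), and \(+\infty\) otherwise. We use the chain rule, the decrease of \(\cH\) under measurable maps, and Pinsker's inequality \(\|\mu-\mu'\|_{\TV}^2\le2\cH(\mu|\mu')\). We also use Han's inequality: if \(\mu^I\) denotes the marginal of \(\mu\in\cP(E^N)\) on the coordinates in \(I\), then
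\begin{equation}\label{eq:han}
\binom Nk^{-1}\sum_{|I|=k}\cH(\mu^I|\pi^{\otimes k})\le\frac kN\cH(\mu|\pi^{\otimes N}),\qquad\pi\in\cP(E).
\end{equation}
A function \(F(x,\mu)\) of a path and a measure is \emph{monotone} on a set of measures if
\[
\langle F(\cdot,\mu)-F(\cdot,\mu'),\mu-\mu'\rangle\ge0
\]
for all \(\mu,\mu'\) in that set. Constants \(C\) may change from line to line and never depend on \(N\) or on the profile.

\subsection{The games}
The cost of player \(i\) is
\[
J_i(\ba)=\E^{\ba}\Big[\int_0^TL(t,X^i_t,\alpha^i_t)\Id t+\Phi_i\Big],
\]
where \(\Phi_i\) is a function of \((X^1,\dots,X^N)\). In Section~\ref{sec:bounded} it is \(F(X^i,\mu^N)\).

\begin{definition}
A profile \(\ba\) is an \(\epsilon\)-equilibrium if
\[
\frac1N\sum_{i=1}^N\Big(J_i(\ba)-\inf_\gamma J_i(\gamma,\ba^{-i})\Big)\le\epsilon,
\]
where \((\gamma,\ba^{-i})\) is the profile in which \(\alpha^i\) is replaced by the control \(\gamma\). Nash equilibria correspond to \(\epsilon=0\).
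\end{definition}

For the limit problem, consider a single triple \((\xi,B,W)\) with its augmented natural filtration, and the solution \(X\) of \eqref{eq:driftless}. A \emph{strategy} is a non-anticipative Borel functional \(a_t=a(t,\xi,B,W)\) with values in \(A\). Let \(D^a_t\) be the stochastic exponential of \(\int\sigma^{-1}a\cdot\Id B\) at time \(t\). Since \(B\) is independent of \((\xi,W)\), we have \(\E^0[D^a_T|W]=1\). Hence the conditional law \(\rho^a\) of \(X\) given \(W\) under \(D^a_T\P^0\) satisfies
\[
\langle\varphi,\rho^a\rangle=\E^0[D^a_T\,\varphi(X)\,|\,W].
\]
Let \(\cQ\subset\cP(E)\) be a convex Borel set that contains each \(\rho^a\) almost surely. A \emph{coupling} is a bounded measurable function \(F\colon E\times\cQ\to\R\). Except in Section~\ref{sec:singular}, \(\cQ=\cP(E)\).

\begin{definition}
A pair \((\bar a,\rho)\) is a mean field equilibrium if \(\rho=\rho^{\bar a}\) and \(\bar a\) minimizes, over all strategies \(a\),
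\[
J(a;\rho)=\E^0\Big[D^a_T\Big(\int_0^TL(t,X_t,a_t)\Id t+F(X,\rho)\Big)\Big].
\]
\end{definition}

The following conditions are in force throughout.

\begin{assumption}\label{ass}
\begin{enumerate}
\item The coefficients \(\sigma\) and \(\nu\) are bounded, measurable, and Lipschitz in space uniformly in time. The matrix \(\sigma\) is square and \(\sigma\sigma^{\mathrm T}\ge\delta I\) for some \(\delta>0\).
\item The set \(A\subset\R^d\) is nonempty, compact and convex.
\item The function \(L\) is bounded and measurable. For some \(\lambda>0\), the map \(a\mapsto L(t,z,a)-\frac\lambda2|a|^2\) is continuous and convex on \(A\) for all \((t,z)\).
\end{enumerate}
\end{assumption}

We abbreviate
\[
\kappa=\lambda\delta,\qquad R=\operatorname{diam}(A)/\sqrt\delta,\qquad\Theta=4e^{2R^2T}.
\]

\begin{remark}
Bounded actions correspond to a Lipschitz Hamiltonian. The usual costs \(\int_0^Tf(x_t,\mu_t)\Id t+g(x_T,\mu_T)\) are monotone couplings if \(f\) and \(g\) are bounded, measurable and monotone. By the verification theorem, the feedback controls given by a classical solution of the Nash system form a \(0\)-equilibrium. The coefficient \(\nu\) may vanish and need not be divergence free.
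\end{remark}

\section{Well-posedness of the mean field game}\label{sec:wp}

Given a mean field equilibrium \((\bar a,\rho)\), we put \(\bar J=J(\bar a;\rho)\) and \(\bar\alpha^i_t=\bar a(t,\xi^i,B^i,W)\). We first show that, as long as the coupling is frozen at \(\rho\), observing the other players is of no use.

\begin{lemma}[Verification]\label{lem:verif}
For every profile \(\ba\) and every \(i\),
\[
\E^{\ba}\Big[\int_0^TL(t,X^i_t,\alpha^i_t)\Id t+F(X^i,\rho)\Big]\ge\bar J+\frac\lambda2\,\E^{\ba}\int_0^T|\alpha^i_t-\bar\alpha^i_t|^2\Id t,
\]
with equality if \(\alpha^i=\bar\alpha^i\).
\end{lemma}

\begin{proof}
Let \(\mathsf H(t,z,p)=\min_{a\in A}\{L(t,z,a)+p\cdot\sigma(t,z)^{-1}a\}\). This function is Lipschitz in \(p\) and bounded at \(p=0\). By the theorem of Pardoux and Peng~\cite{PP}, there are \(U_0\in L^2(\sigma(\xi))\) and square integrable processes \(Z,Z^0\), adapted to \((\xi,B,W)\), such that
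\[
F(X,\rho)=U_0-\int_0^T\mathsf H(t,X_t,Z_t)\Id t+\int_0^TZ_t\cdot\Id B_t+\int_0^TZ^0_t\cdot\Id W_t .
\]
Let \(\hat a_t\) be the unique minimizer in \(\mathsf H(t,X_t,Z_t)\). Evaluate these functionals at \((\xi^i,B^i,W)\). The density of \(\P^{\ba}\) is in \(L^2(\P^0)\), so the integrals against \(B^{i,\ba}\) and \(W\) are \(\P^{\ba}\)-martingales, by the Cauchy--Schwarz and Burkholder--Davis--Gundy inequalities. The left-hand side in the lemma therefore equals
\[
\E^0U_0+\E^{\ba}\int_0^T\big(L(t,X^i_t,\alpha^i_t)+Z_t\cdot\theta^i_t-\mathsf H(t,X^i_t,Z_t)\big)\Id t .
\]
By uniform convexity the integrand is at least \(\frac\lambda2|\alpha^i_t-\hat a_t|^2\), and it vanishes when \(\alpha^i_t=\hat a_t\). The same identity holds in the one-player problem. There, the optimality of \(\bar a\) forces \(\bar a=\hat a\) almost everywhere and \(\bar J=\E^0U_0\).
\end{proof}

\begin{proposition}\label{prop:exist}
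Let \(F\) be monotone on \(\cQ\), and let \(s\mapsto F(x,(1-s)\mu+s\mu')\) be continuous on \([0,1]\) for all \(x\in E\) and \(\mu,\mu'\in\cQ\). Then there is a unique mean field equilibrium.
\end{proposition}

\begin{proof}
Let \(\cK\) be the set of all densities \(D^a_T\), a bounded subset of \(L^2(\P^0)\). The density determines the strategy almost everywhere, so we may define
\[
\ell(D^a_T)=\E^0\int_0^TD^a_t\,L(t,X_t,a_t)\Id t,\qquad\cT D^a_T=F(X,\rho^a).
\]
The process \(D_t=(1-s)D^a_t+sD^b_t\) is the density process of the strategy \(((1-s)D^a_ta_t+sD^b_tb_t)/D_t\). Hence \(\cK\) and \(\ell\) are convex.

Suppose that \(D^{a_n}_T\to D_T\) in \(L^2\). Then the density processes and their integrands \(D^{a_n}\sigma^{-1}a_n\) converge in \(L^2(\mathrm dt\otimes\P^0)\). Since \(\E^0[1/D^{a_n}_T]\le C\), the limit is positive. Thus \(a_n\) converges in measure to a strategy \(a\) with \(D_T=D^a_T\), and \(\ell(D^{a_n}_T)\to\ell(D_T)\). It follows that \(\cK\) is weakly compact and \(\ell\) is weakly lower semicontinuous.

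With \((\cdot,\cdot)\) the scalar product of \(L^2(\P^0)\), conditioning on \(W\) gives
\[
(\cT D^a_T-\cT D^b_T,D^a_T-D^b_T)=\E^0\langle F(\cdot,\rho^a)-F(\cdot,\rho^b),\rho^a-\rho^b\rangle\ge0 .
\]
For \(D'\in\cK\), consider the weakly compact set
\[
\mathcal C(D')=\{D\in\cK:\ \ell(D')-\ell(D)+(\cT D',D'-D)\ge0\}.
\]
A convex combination \(D=\sum_ks_kD_k\) belongs to some \(\mathcal C(D_k)\), because
\[
\sum_ks_k\big[\ell(D_k)-\ell(D)+(\cT D_k,D_k-D)\big]\ge\sum_ks_k(\cT D,D_k-D)=0 .
\]
Fan's lemma~\cite[Lemma 1]{Fan} states that compact sets with this covering property have a common point \(D\). Take \(D'=D+s(D''-D)\), use the convexity of \(\ell\), divide by \(s\) and let \(s\downarrow0\). By dominated convergence,
\[
\ell(D'')+(\cT D,D'')\ge\ell(D)+(\cT D,D)\qquad\text{for all }D''\in\cK .
\]
This says that the strategy of \(D\) is an equilibrium.

If \((a,\rho)\) and \((a',\rho')\) are two equilibria, monotonicity gives
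\[
\big(J(a';\rho)-J(a;\rho)\big)+\big(J(a;\rho')-J(a';\rho')\big)\le0 .
\]
Both differences are nonnegative, hence zero. Lemma~\ref{lem:verif} for one player gives \(a=a'\).
\end{proof}

\section{Relative entropy for bounded couplings}\label{sec:bounded}

Fix a mean field equilibrium \((\bar a,\rho)\) and a profile \(\ba\). From now on \(\P=\P^{\ba}\), with expectation \(\E\), and \(\bar\P\) is the measure of the profile \(\bar{\ba}=(\bar\alpha^1,\dots,\bar\alpha^N)\). Let \(\rho^N\) be the conditional law of \((X^1,\dots,X^N)\) given \(W\) under \(\P\). Define
\[
\bar\theta^i=\sigma(\cdot,X^i)^{-1}\bar\alpha^i,\qquad\beta^i=\theta^i-\bar\theta^i,\qquad h_i=\frac12\,\E\int_0^T|\beta^i_t|^2\Id t,\qquad h=\frac1N\sum_{i=1}^Nh_i .
\]
Then \(|\beta^i|\le R\) and \(\cH(\P|\bar\P)=Nh\). Under \(\bar\P\) the conditional law of the players is \(\rho^{\otimes N}\), and \(W\) has the same law under both measures. The chain rule gives
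\begin{equation}\label{eq:chain}
\E\,\cH(\rho^N|\rho^{\otimes N})\le Nh .
\end{equation}
It therefore suffices to estimate \(h\). Let \(\zeta^i_t\) be the stochastic exponential of \(-\int\beta^i\cdot\Id B^{i,\ba}\), and put
\[
\zeta^i=\zeta^i_T=\cE\Big(\int\bar\theta^i\cdot\Id B^i\Big)\Big/\cE\Big(\int\theta^i\cdot\Id B^i\Big).
\]
For \(I\subset\{1,\dots,N\}\), the measure \(\prod_{i\in I}\zeta^i\,\P\) belongs to the profile in which the players of \(I\) have switched to \(\bar a\).

\begin{lemma}[Decoupling]\label{lem:dec}
Under \(\prod_{i\in I}\zeta^i\,\P\), the process \(W\) is a Brownian motion and, given \(W\), the paths \((X^i)_{i\in I}\) are independent with law \(\rho\).
\end{lemma}

\begin{proof}
The measure equals \(\prod_{i\in I}\cE(\int\bar\theta^i\cdot\Id B^i)\,\mathbb Q\), where \(\mathbb Q=\cE(\mathcal M)\,\P^0\) and \(\mathcal M\) is a stochastic integral with bounded integrand that has zero covariation with \(W\) and with \(B^i\), \(i\in I\). By Girsanov's theorem, \(((\xi^i,B^i)_{i\in I},W)\) has the same law under \(\mathbb Q\) as under \(\P^0\). For \(i\in I\), the path \(X^i\) and the factor \(\cE(\int\bar\theta^i\cdot\Id B^i)\) are the functionals \(X\) and \(D^{\bar a}_T\) evaluated at \((\xi^i,B^i,W)\). The claim follows from the definition of \(\rho=\rho^{\bar a}\).
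\end{proof}

\begin{lemma}[Moments of the weights]\label{lem:mom}
For every stopping time \(\tau\le T\),
\[
\E(\zeta^i_\tau-1)^2\le\Theta h_i,\qquad\E\frac{(\zeta^i_\tau-1)^2}{\zeta^i_\tau}\le\Theta h_i .
\]
\end{lemma}

\begin{proof}
Both \(\varphi(z)=(z-1)^2\) and \(\varphi(z)=(z-1)^2/z\) are convex on \((0,\infty)\) and satisfy \(\frac12z^2\varphi''(z)\le2+2\varphi(z)\). Since \(\beta^i\) is bounded, \(\zeta^i\) has finite moments of all positive and negative orders. It\^o's formula gives
\[
\E\varphi(\zeta^i_t)\le4h_i+2R^2\int_0^t\E\varphi(\zeta^i_s)\Id s .
\]
Gronwall's lemma proves the claim for \(\tau=T\), and Jensen's inequality extends it to all \(\tau\).
\end{proof}

The next statement is the only place where the equilibrium property is used.

\begin{proposition}\label{prop:nash}
Let \(\Delta_i=\Phi_i-F(X^i,\rho)\). For every profile,
\begin{equation}\label{eq:one}
J_i(\bar\alpha^i,\ba^{-i})-J_i(\ba)\le-\kappa h_i+\E[(\zeta^i-1)\Delta_i].
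\end{equation}
In particular, every \(\epsilon\)-equilibrium satisfies
\begin{equation}\label{eq:nash}
\kappa h\le\epsilon+\frac1N\sum_{i=1}^N\E[(\zeta^i-1)\Delta_i].
\end{equation}
\end{proposition}

\begin{proof}
Since \(|\alpha^i-\bar\alpha^i|^2\ge\delta|\beta^i|^2\), Lemma~\ref{lem:verif} gives \(J_i(\ba)\ge\bar J+\kappa h_i+\E\Delta_i\). Its equality case gives \(J_i(\bar\alpha^i,\ba^{-i})=\bar J+\E[\zeta^i\Delta_i]\).
\end{proof}

We now extract an independent sample from the players. For \(\Lambda\ge2\), let
\[
\tau_i=\inf\{t\le T:\zeta^i_t\ge\Lambda\},\qquad\eta^i=\zeta^i_{\tau_i\wedge T}\in(0,\Lambda],
\]
with \(\inf\emptyset=\infty\).

\begin{lemma}[An exact sample]\label{lem:sample}
On an extension of \((\Omega,\cF,\P)\) there are random paths \(Y^1,\dots,Y^N\), with \(Y^i=X^i\) on \(\{\tau_i>T\}\), that have the following property. Let \(U_1,\dots,U_N\) be independent uniform variables on \([0,1]\), independent of everything else, and let
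\[
S=\{i:U_i\le\eta^i/\Lambda\}.
\]
Then the events \(\{i\in S\}\) are independent, have probability \(1/\Lambda\), and are jointly independent of \(W\). Given \((S,W)\), the paths \((Y^i)_{i\in S}\) are independent with law \(\rho\).
\end{lemma}

\begin{proof}
We let \(Y^i\) follow \(X^i\) until \(\tau_i\) and continue it with fresh noise and the strategy \(\bar a\). Enlarge \((\Omega,\cF,\P^0)\) by independent Brownian motions \(\check B^1,\dots,\check B^N\) and put
\[
\hat B^i_t=B^i_{t\wedge\tau_i}+\check B^i_t-\check B^i_{t\wedge\tau_i}.
\]
By L\'evy's theorem, \((\hat B^1,\dots,\hat B^N,W)\) is a Brownian motion under \(\P^0\). Let \(Y^i\) solve \eqref{eq:driftless} with \(\hat B^i\) in place of \(B^i\), and let
\[
\hat\theta^i_t=\sigma(t,Y^i_t)^{-1}\bar a(t,\xi^i,\hat B^i,W).
\]
Up to time \(\tau_i\) we have \(Y^i=X^i\) and \(\hat\theta^i=\bar\theta^i\). We extend \(\P\) by multiplying its density by
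\[
\prod_{i=1}^N\cE\Big(\int\one_{\{t>\tau_i\}}\hat\theta^i_t\cdot\Id\check B^i_t\Big).
\]
This factor has conditional expectation one given \(\cF\), so \(\P\) is unchanged on \(\cF\).

Multiplication by \(\eta^i\) replaces the two factors of the density that carry the index \(i\) by
\[
\cE\Big(\int\hat\theta^i\cdot\Id\hat B^i\Big)\;\cE\Big(\int\one_{\{t>\tau_i\}}\theta^i_t\cdot\Id B^i_t\Big).
\]
The second integral has zero covariation with \(W\) and with every \(\hat B^j\). The proof of Lemma~\ref{lem:dec} therefore applies with \(\hat B^i\) in place of \(B^i\). For every \(I\), it shows that \((W,(Y^i)_{i\in I})\) has under \(\prod_{i\in I}\eta^i\,\P\) the law that \((W,(X^i)_{i\in I})\) has under \(\bar\P\).

Let \(\Psi\) be bounded and measurable. Integrating over the uniform variables gives
\[
\E\big[\one_{\{S=I\}}\Psi(W,(Y^i)_{i\in I})\big]
=\E\Big[\prod_{i\in I}\frac{\eta^i}\Lambda\prod_{j\notin I}\Big(1-\frac{\eta^j}\Lambda\Big)\Psi(W,(Y^i)_{i\in I})\Big].
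\]
Expand the second product. Each resulting term contains \(\prod_{i\in I'}\eta^i\) for some \(I'\supset I\), and the expectation of \(\Psi\) against this weight does not depend on \(I'\). The sum is therefore
\[
\Lambda^{-|I|}(1-\Lambda^{-1})^{N-|I|}\;\bar\E\,\Psi(W,(X^i)_{i\in I}),
\]
which proves the lemma.
\end{proof}

To state the main result, let \(V^0,V^1,\dots\) be conditionally independent with law \(\rho\) given \(W\). Put \(\pi_n=\frac1n\sum_{j=1}^n\delta_{V^j}\), with \(\pi_0=\rho\), and \(\pi_n^+=\frac1{n+1}\sum_{j=0}^n\delta_{V^j}\). The \emph{sampling error} is
\begin{equation}\label{eq:e}
e(n)=\E\big|F(V^0,\pi_n)-F(V^0,\rho)\big|^2+\E\big|F(V^0,\pi_n^+)-F(V^0,\pi_n)\big| .
\end{equation}
It does not involve the \(N\)-player game.

\begin{theorem}\label{thm:main}
Let \(F\colon E\times\cP(E)\to[-M,M]\) be measurable and monotone, let \((\bar a,\rho)\) be a mean field equilibrium, and let \(\Phi_i=F(X^i,\mu^N)\). Then every \(\epsilon\)-equilibrium satisfies
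\[
\frac1N\,\E\,\cH(\rho^N|\rho^{\otimes N})\le h\le\frac{4\epsilon}\kappa+C\Big(\frac1N+\sup_{n\ge N/C}e(n)\Big).
\]
The constant \(C\) is bounded by a universal polynomial in \(M\), \(1/\kappa\) and \(\Theta\).
\end{theorem}

\begin{remark}
The constant does not depend on \(d\), \(\nu\) or \(\rho_0\). If \(F\) is Lipschitz in total variation, replacing \(\mu^N\) by the empirical measure of the other players changes each cost by \(O(1/N)\). That convention is therefore covered by increasing \(\epsilon\).
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:sample} with \(\Lambda=2+64M\Theta/\kappa\). Let \(\hat\mu\) and \(\hat\mu^{-i}\) be the empirical measures of \((Y^j)_{j\in S}\) and \((Y^j)_{j\in S\setminus\{i\}}\), where the empirical measure of the empty family is \(\rho\). Put
\[
q=\frac{\Lambda|S|}N\in[0,\Lambda],\qquad\Delta=F(\cdot,\mu^N)-F(\cdot,\rho),\qquad\hat\Delta=F(\cdot,\hat\mu)-F(\cdot,\rho).
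\]
Both functions are bounded by \(2M\).

\emph{Step 1: truncation.} By Chebyshev's inequality and Lemma~\ref{lem:mom},
\begin{equation}\label{eq:p}
p:=\frac\Lambda N\sum_i\P(\tau_i\le T)\le\frac{\Lambda\Theta h}{(\Lambda-1)^2}\le\frac{4\Theta h}\Lambda,
\qquad\text{so that}\qquad8Mp\le\frac{\kappa h}2 .
\end{equation}
On \(\{\tau_i>T\}\) we have \(\zeta^i=\eta^i\) and \(X^i=Y^i\). On the complement, both \(\zeta^i\) and \(\eta^i\) have integral \(\Lambda\P(\tau_i\le T)\). Integrating over \(U_i\) gives \(\E[\eta^i\Delta(Y^i)]=\Lambda\E[\one_{\{i\in S\}}\Delta(Y^i)]\). Hence \eqref{eq:nash} yields
\begin{equation}\label{eq:s1}
\kappa h\le\epsilon+4Mp+\E\langle\Delta,q\hat\mu-\mu^N\rangle .
\end{equation}

\emph{Step 2: monotonicity.} Since \(\langle\hat\Delta-\Delta,\hat\mu-\mu^N\rangle\ge0\), we have
\begin{equation}\label{eq:s2}
\langle\Delta,q\hat\mu-\mu^N\rangle\le(q-1)\langle\Delta,\mu^N\rangle+q\langle\hat\Delta,\hat\mu-\mu^N\rangle .
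\end{equation}
In the first term, integration over the uniform variables replaces \(q-1\) by \(N^{-1}\sum_i(\eta^i-1)\). These summands are orthogonal, because \(\E[\eta^i\eta^j]=\E\eta^i=1\) for \(i\ne j\). By Lemma~\ref{lem:mom},
\begin{equation}\label{eq:s3}
\E\big[(q-1)\langle\Delta,\mu^N\rangle\big]\le2M\sqrt{\Theta h/N}.
\end{equation}

\emph{Step 3: reduction to the sample.} In the second term of \eqref{eq:s2} we replace \(X^i\) by \(Y^i\). Since \(q\le\Lambda\), this gives
\begin{equation}\label{eq:s4}
\E\big[q\langle\hat\Delta,\hat\mu-\mu^N\rangle\big]\le4Mp+\frac1N\sum_i\E\big[(\Lambda\one_{\{i\in S\}}-q)\hat\Delta(Y^i)\big].
\end{equation}
Write \(\hat\Delta(Y^i)=G_i+G_i'\) with
\[
G_i=F(Y^i,\hat\mu^{-i})-F(Y^i,\rho),\qquad G_i'=F(Y^i,\hat\mu)-F(Y^i,\hat\mu^{-i}).
\]
The variable \(G_i\) does not depend on \(U_i\), and \(G_i'\) vanishes unless \(i\in S\). Lemma~\ref{lem:sample} therefore gives
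\[
\E[\eta^iG_i^2]+\Lambda\E|G_i'|=\E\big[G_i^2+|G_i'|\;\big|\;i\in S\big]=\E\,e(n')=:\bar e,
\]
where \(n'\) is binomial with parameters \(N-1\) and \(1/\Lambda\). The same lemma gives \(\E(q-1)^2\le\Lambda/N\). From \(1\le2\eta^i+(\eta^i-1)^2\) we get \(\E G_i^2\le2\bar e+4M^2\Theta h_i\). By the Cauchy--Schwarz inequality and Lemma~\ref{lem:mom},
\begin{align}
\E\big[(\Lambda\one_{\{i\in S\}}-q)\hat\Delta(Y^i)\big]
&\le\E[(\eta^i-1)G_i]+\E[(1-q)G_i]+\Lambda\E|G_i'|\notag\\
&\le\sqrt{\Theta h_i\,\bar e}+\sqrt{\Lambda/N}\,\sqrt{2\bar e+4M^2\Theta h_i}+\bar e .\label{eq:s5}
\end{align}

\emph{Step 4: conclusion.} Average \eqref{eq:s5} over \(i\), using the concavity of the square root, and combine it with \eqref{eq:p}--\eqref{eq:s4}. We obtain
\[
\frac{\kappa h}2\le\epsilon+\sqrt{\Theta h}\,\Big(\frac{2M(1+\sqrt\Lambda)}{\sqrt N}+\sqrt{\bar e}\Big)+\sqrt{\frac{2\Lambda\bar e}N}+\bar e .
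\]
Young's inequality gives \(\kappa h\le4\epsilon+C(\bar e+1/N)\). The mean of \(n'\) is at least \(N/(2\Lambda)\), so Chebyshev's inequality gives \(\P(n'<N/(4\Lambda))\le8\Lambda/N\). Since \(e\le4M^2+2M\),
\[
\bar e\le\sup_{n\ge N/(4\Lambda)}e(n)+\frac{8\Lambda(4M^2+2M)}N .
\]
Together with \eqref{eq:chain}, this proves the theorem.
\end{proof}

\begin{corollary}\label{cor:main}
Let \(F\colon E\times\cP(E)\to[-M,M]\) be measurable and monotone. In each of the following cases there is a unique mean field equilibrium.
\begin{enumerate}
\item If \(F(x,\cdot)\) is weakly continuous for every \(x\), then \(h\to0\) along every sequence of \(\epsilon_N\)-equilibria with \(\epsilon_N\to0\).
\item Suppose that there is a measurable function \(F'(x,\mu,y)\), bounded by \(M\), such that
\begin{equation}\label{eq:c11}
\big|F(x,\mu')-F(x,\mu)-\langle F'(x,\mu,\cdot),\mu'-\mu\rangle\big|\le M\|\mu'-\mu\|_{\TV}^2
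\end{equation}
for all \(x,\mu,\mu'\). Then every \(\epsilon\)-equilibrium satisfies
\[
\E\,\cH(\rho^N|\rho^{\otimes N})\le Nh\le C(1+N\epsilon).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Proposition~\ref{prop:exist} applies in both cases. In the first, \(\pi_n\) and \(\pi_n^+\) converge weakly to \(\rho\) almost surely, so \(e(n)\to0\) by dominated convergence.

In the second case we interpolate as in \cite{JT}. Let \(\pi^k=\frac1n\sum_{j=1}^k\delta_{V^j}+(1-\frac kn)\rho\). By \eqref{eq:c11},
\[
F(V^0,\pi^k)-F(V^0,\pi^{k-1})=\frac1n\langle F'(V^0,\pi^{k-1},\cdot),\delta_{V^k}-\rho\rangle+r_k,\qquad|r_k|\le\frac{4M}{n^2}.
\]
Given \((W,V^0)\), the main terms are martingale differences bounded by \(2M/n\). Hence the first term of \(e(n)\) is at most \(36M^2/n\). The second is at most \(6M/n\), because \(F\) is \(3M\)-Lipschitz in total variation. Theorem~\ref{thm:main} concludes.
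\end{proof}

\begin{remark}
Condition \eqref{eq:c11} holds for the smooth couplings of \cite{CDLL}. It also holds, with vanishing left-hand side, for
\[
F(x,\mu)=\int_0^T\!\!\int k(x_t,z)\,\mu_t(\mathrm dz)\Id t
\]
whenever \(k\) is bounded and measurable. This coupling is monotone if the symmetric part of \(k\) is positive semidefinite. Discontinuous examples are the rank interaction \(k(z,z')=\operatorname{sign}(z-z')\) and the congestion cost \(k(z,z')=\sum_l\one_{Q_l}(z)\one_{Q_l}(z')\) for a Borel partition \((Q_l)\).
\end{remark}

\section{Local and singular couplings}\label{sec:singular}

In this section \(\sigma=I\), the matrix \(\nu\) is constant, and \(\rho_0\) has a bounded density. We also fix a bounded measurable terminal cost \(g\colon\R^d\to\R\). The couplings below are no longer bounded on \(\cP(E)\), but they are defined for measures of any mass. We can therefore work directly with
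\[
\tilde\mu=\frac1N\sum_{j=1}^N\zeta^j\delta_{X^j}.
\]

\begin{lemma}\label{lem:dens}
Let \(Z_t=Z_0+\int_0^tb_s\Id s+cB_t\), where \(c\in\{1,\sqrt2\}\), \(b\) is progressively measurable with \(|b|\le b_0\), and \(Z_0\) has a bounded density \(u_0\). Then \(Z_t\) has a density \(u_t\), and
\[
\sup_{t\le T}\|u_t\|_{L^\infty}+\int_0^T\|\nabla u_t\|_{L^2}^2\Id t\le C(d,T,b_0,\|u_0\|_{L^\infty}).
\]
\end{lemma}

\begin{proof}
Let \(u_t\) be the law of \(Z_t\), let \(j_t(\mathrm dz)=\E[b_t;Z_t\in\mathrm dz]\), and let \(p_t\) be the density of \(cB_t\). It\^o's formula gives
\[
u_t=p_t*u_0-\int_0^t\nabla p_{t-s}*j_s\Id s,\qquad\text{hence}\qquad u_t\le p_t*u_0+b_0\int_0^t|\nabla p_{t-s}|*u_s\Id s .
\]
Iterate this inequality between measures, using \(\|\nabla p_t\|_{L^1}\le Ct^{-1/2}\). The \(n\)-th term has a density bounded by \(\|u_0\|_{L^\infty}(C\sqrt T)^n/\Gamma(1+n/2)\), and the mass of the remainder tends to zero. This proves the \(L^\infty\) bound. Consequently \(u_0\in L^2\) and \(j\in L^2([0,T]\times\R^d)\). The gradient bound is the energy inequality for \(\partial_tu=\frac{c^2}2\Delta u-\nabla\cdot j\).
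\end{proof}

We apply the lemma in two ways. Applied to \(X-\nu W\) conditionally on \(W\), it gives a deterministic \(C_*\) such that, for every strategy \(a\), almost surely
\begin{equation}\label{eq:reg}
\sup_{t\le T}\|\rho^a_t\|_{L^\infty}+\int_0^T\|\nabla\rho^a_t\|^2_{L^2}\Id t\le C_* .
\end{equation}
Accordingly, we let \(\cQ\) be the set of laws whose time marginals have densities bounded by \(C_*\). Applied to \(X^i-X^j\), in which \(W\) cancels, it shows that this difference has a uniformly bounded density under every profile.

For a function \(V\) on \(\R^d\), put \([V]^2=\int_{|z|\le1}V^2\Id z+\sup_{|z|>1}V(z)^2\).

\begin{lemma}[Weighted law of large numbers]\label{lem:lln}
For every profile, every bounded measurable \(V\), every \(i\) and every \(t\),
\[
\E\Big[\zeta^i\Big|\frac1N\sum_{j\ne i}\big(\zeta^jV(X^i_t-X^j_t)-V*\rho_t(X^i_t)\big)\Big|^2\Big]\le\frac{C[V]^2}N .
\]
\end{lemma}

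\begin{proof}
Write \(V_{ij}=V(X^i_t-X^j_t)\) and \(v_i=V*\rho_t(X^i_t)\). For distinct \(i,j,l\), Lemma~\ref{lem:dec} gives
\[
\E[\zeta^i\zeta^j\zeta^lV_{ij}V_{il}]=\E[\zeta^i\zeta^jV_{ij}v_i]=\E[\zeta^iv_i^2].
\]
Thus the cross terms vanish, and the \(j\)-th diagonal term is at most \(N^{-2}\E[\zeta^i(\zeta^j)^2V_{ij}^2]\). Now
\[
\zeta^i(\zeta^j)^2\le e^{R^2T}\,\zeta^i\,\cE\Big(-2\int\beta^j\cdot\Id B^{j,\ba}\Big).
\]
The product of the last two factors is a probability density under which \(X^i\) and \(X^j\) have the bounded drifts \(\bar\alpha^i\) and \(2\bar\alpha^j-\alpha^j\). By Lemma~\ref{lem:dens}, the expectation of \(V_{ij}^2\) under it is at most \(C[V]^2\).
\end{proof}

We begin with local couplings. Let \(f\colon\R^d\times[0,\infty)\to\R\) be Lipschitz and nondecreasing in the second variable, with \(f(\cdot,0)\) bounded. Let \(\chi\) be an even bounded probability density supported in the unit ball, and let \(\chi_r=r^{-d}\chi(\cdot/r)\). Define
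\begin{align*}
F(x,\mu)&=g(x_T)+\int_0^Tf\big(x_t,\mu_t(x_t)\big)\Id t,&&\mu\in\cQ,\\
F^r(x,\mu)&=g(x_T)+\int_0^T\big[\chi_r*f(\cdot,\chi_r*\mu_t)\big](x_t)\Id t,&&\mu\text{ a finite positive measure}.
\end{align*}
In the first line, \(\mu_t(z)\) is the upper limit of the averages of the density over the balls of centre \(z\) and radius \(1/n\).

\begin{theorem}\label{thm:local}
The local coupling \(F\) has a unique mean field equilibrium. Let \(0<r\le1/2\) and \(\Phi_i=F^r(X^i,\mu^N)\). Then every \(\epsilon\)-equilibrium satisfies
\[
\frac1N\,\E\,\cH(\rho^N|\rho^{\otimes N})\le h\le C\Big(\epsilon+r^2+\frac1{Nr^d}\Big),
\]
with \(C\) independent of \(r\).
\end{theorem}

\begin{remark}
The result cannot be extended to \(Nr^d\to0\). Indeed, for \(f(z,u)=\min(u,1)\), the contribution of player \(i\) to \(\mu^N\) then forces \(\Phi_i-g(X^i_T)\to T\) uniformly, and the interaction disappears from the game. If each player is instead omitted from its own empirical measure, the costs change by \(O(1/(Nr^d))\) and the theorem remains valid.
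\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
On \(\cQ\), the coupling \(F\) is bounded, monotone and Lipschitz along segments, so Proposition~\ref{prop:exist} applies. Since \(h\le R^2T/2\), we may assume \(Nr^d\ge1\).

Because \(\chi\) is even and \(f\) is nondecreasing, \(F^r\) is monotone on finite positive measures. In particular,
\[
\langle F^r(\cdot,\mu^N),\tilde\mu-\mu^N\rangle\le\langle F^r(\cdot,\tilde\mu),\tilde\mu-\mu^N\rangle .
\]
Insert this into \eqref{eq:nash}. The Cauchy--Schwarz inequality and Lemma~\ref{lem:mom} give
\begin{equation}\label{eq:Q}
\kappa h\le\epsilon+\sqrt{\Theta hQ},\qquad Q=\max_i\E\big[\zeta^i|F^r(X^i,\tilde\mu)-F(X^i,\rho)|^2\big].
\end{equation}

We split \(Q\) into a fluctuation and a bias. By Jensen's inequality,
\[
|F^r(X^i,\tilde\mu)-F^r(X^i,\rho)|^2\le C\int_0^T\!\!\int\chi_r(y)\,\big|\chi_r*(\tilde\mu_t-\rho_t)(X^i_t-y)\big|^2\Id y\Id t .
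\]
For \(|y|\le r\), apply Lemma~\ref{lem:lln} to \(V=\chi_r(\cdot-y)\), for which \([V]^2\le Cr^{-d}\). The omitted term \(j=i\) is bounded by \(C(1+\zeta^i)/(Nr^d)\), and all moments of \(\zeta^i\) are bounded. Hence
\[
\E\big[\zeta^i|F^r(X^i,\tilde\mu)-F^r(X^i,\rho)|^2\big]\le\frac C{Nr^d}.
\]
For the bias we use the pointwise bound
\[
\big|\chi_r*f(\cdot,\chi_r*\rho_t)(z)-f(z,\rho_t(z))\big|\le Cr+C\int(\chi_r*\chi_r)(y)\,|\rho_t(z-y)-\rho_t(z)|\Id y .
\]
Under \(\zeta^i\P\), the conditional density of \(X^i_t\) is \(\rho_t\le C_*\). Together with \eqref{eq:reg}, this gives
\[
\E\big[\zeta^i|F^r(X^i,\rho)-F(X^i,\rho)|^2\big]\le Cr^2\,\E\int_0^T\big(1+\|\nabla\rho_t\|_{L^2}^2\big)\Id t\le Cr^2 .
\]
Thus \(Q\le C(r^2+1/(Nr^d))\), and Young's inequality in \eqref{eq:Q} concludes.
\end{proof}

We turn to the repulsive Riesz potential \(V(z)=|z|^{-s}\), for which
\[
F(x,\mu)=g(x_T)+\int_0^TV*\mu_t(x_t)\Id t,\qquad
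\Phi_i=g(X^i_T)+\frac1N\sum_{j\ne i}\int_0^TV(X^i_t-X^j_t)\Id t .
\]
All costs are finite by Lemma~\ref{lem:dens}.

\begin{theorem}\label{thm:riesz}
Let \(0<s<d\). There is a unique mean field equilibrium, and every \(\epsilon\)-equilibrium satisfies
\[
\E\,\cH(\rho^N|\rho^{\otimes N})\le Nh\le C(N\epsilon+\omega_N),\qquad
\omega_N=\begin{cases}1,&s<d/2,\\ \log N,&s=d/2,\\ N^{2-d/s},&s>d/2.\end{cases}
\]
\end{theorem}

\begin{proof}
Write \(V(z)=c_s\int_0^\infty e^{-|z|^2/u^2}u^{-s-1}\Id u\). Gaussians are positive definite, so \(F\) is monotone on \(\cQ\). It is also bounded and affine there, and Proposition~\ref{prop:exist} applies.

Let \(V_r\) be the part of the integral over \(u>r\). It is positive definite and satisfies
\[
0\le V_r\le\min(V,V_r(0)),\qquad V_r(0)=c_sr^{-s}/s,\qquad\|V-V_r\|_{L^1}=Cr^{d-s}.
\]
Choose \(r\) so that \(T\Theta V_r(0)=\kappa N/2\). Then \(r\) is a constant multiple of \(N^{-1/s}\), and
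\[
[V_r]^2+Nr^{d-s}\le C\omega_N .
\]
Put \(K_{ij}=\int_0^TV_r(X^i_t-X^j_t)\Id t\) and \(k_i=\int_0^TV_r*\rho_t(X^i_t)\Id t\le C\). The density \(\rho_t\) is bounded, and so is the density of \(X^i_t-X^j_t\) under both \(\P\) and \(\zeta^i\P\). Replacing \(V\) by \(V_r\) in \eqref{eq:nash} therefore costs at most \(Cr^{d-s}\), and we obtain
\begin{align*}
\kappa h\le\epsilon+\frac{C\omega_N}N&+\frac1{N^2}\sum_{i\ne j}\E\big[(\zeta^i-1)(\zeta^jK_{ij}-k_i)\big]\\
&-\frac1{N^2}\sum_{i\ne j}\E\big[(\zeta^i-1)(\zeta^j-1)K_{ij}\big].
\end{align*}
By the Cauchy--Schwarz inequality and Lemmas~\ref{lem:mom} and~\ref{lem:lln}, the first double sum, with its prefactor, is at most \(C\sqrt{h\omega_N/N}\). The matrix \((K_{ij})\) is positive semidefinite with diagonal entries \(TV_r(0)\). Hence the last term, including its sign, is at most
\[
\frac{TV_r(0)}{N^2}\sum_i\E(\zeta^i-1)^2\le\frac{TV_r(0)\Theta h}N=\frac{\kappa h}2 .
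\]
Young's inequality completes the proof.
\end{proof}

\section{Conditional propagation of chaos}\label{sec:chaos}

Each of the preceding bounds on \(h\) yields conditional propagation of chaos in total variation on path space. Let \(\rho^{N,I}\) be the conditional law of \((X^i)_{i\in I}\) given \(W\).

\begin{corollary}
For every profile, every \(k\le N\) and every measurable \(\varphi\colon E\to[-1,1]\),
\begin{gather*}
\E\sup_{t\le T}\cH(\rho^N_t|\rho_t^{\otimes N})\le Nh,\qquad
\binom Nk^{-1}\sum_{|I|=k}\E\|\rho^{N,I}-\rho^{\otimes k}\|_{\TV}^2\le2kh,\\
\E\,\langle\varphi,\mu^N-\rho\rangle^2\le C\Big(h+\frac1N\Big).
\end{gather*}
In particular, for Nash equilibria in the setting of Corollary~\ref{cor:main}(2), or of Theorem~\ref{thm:riesz} with \(s<d/2\), estimate \eqref{eq:goal} holds and \(\langle\varphi,\mu^N\rangle\) converges at the rate \(N^{-1/2}\).
\end{corollary}

\begin{proof}
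The first two bounds follow from \eqref{eq:chain}, by projection onto time \(t\) and by the inequalities of Han \eqref{eq:han} and Pinsker. For the third, Lemma~\ref{lem:mom} gives \(\E\langle\varphi,\mu^N-\tilde\mu\rangle^2\le\Theta h\). By Lemma~\ref{lem:dec}, the variables \(\zeta^i\varphi(X^i)-\langle\varphi,\rho\rangle\) are orthogonal. Their second moments are bounded, so \(\E\langle\varphi,\tilde\mu-\rho\rangle^2\le C/N\).
\end{proof}

Exact equilibria need not be known to exist for every coupling considered above. Approximate ones are supplied by the following converse.

\begin{proposition}
The profile \(\bar{\ba}\) is an \(\epsilon_N\)-equilibrium with \(\epsilon_N=\frac{\Theta}{4\kappa}\,\bar\E\Delta_1^2\).
\end{proposition}

\begin{proof}
Apply \eqref{eq:one} to \(\ba=(\gamma,\bar{\ba}^{-1})\), for which \(\zeta^1\P=\bar\P\). By Lemma~\ref{lem:mom},
\[
J_1(\bar{\ba})-J_1(\gamma,\bar{\ba}^{-1})\le-\kappa h_1+\sqrt{\Theta h_1\,\bar\E\Delta_1^2}\le\epsilon_N .
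\]
The other players are treated in the same way.
\end{proof}

By the estimates above with \(\zeta^j=1\), we have \(\epsilon_N=O(1/N)\) under \eqref{eq:c11} and for Riesz potentials with \(s<d/2\). For local couplings with \(Nr^d\ge1\) we have \(\epsilon_N=O(r^2+1/(Nr^d))\).

\appendix
\section{Optimality}

We first show that the total entropy need not tend to zero.

\begin{proposition}
There is a game satisfying the assumptions of Corollary~\ref{cor:main}(2) which has, for every \(N\ge2\), a Nash equilibrium with \(\E\,\cH(\rho^N|\rho^{\otimes N})\ge1/256\).
\end{proposition}

\begin{proof}
Take \(d=T=\sigma=1\), \(\nu=0\), \(A=[-1,1]\), \(L=a^2/2\), and \(\xi^i=\pm1\) with equal probabilities. With \(\varphi(x)=\sin(x_1-x_0)\) and \(\psi(x)=\operatorname{sign}x_0\), let
\[
F(x,\mu)=\varphi(x)\langle\psi,\mu\rangle-\psi(x)\langle\varphi,\mu\rangle .
\]
This coupling is linear and antisymmetric, hence monotone, and its equilibrium is \(\bar a=0\). Moreover,
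\[
\Phi_i=c_i\varphi(X^i)-\frac{\xi^i}N\sum_{j\ne i}\varphi(X^j),\qquad c_i=\frac1N\sum_{j\ne i}\xi^j .
\]
For \(|c|\le1\), let \(a^c\) be the functional of \(B\) that is optimal in the one-player problem with terminal cost \(c\varphi\). Put \(\alpha^i=a^{c_i}(B^i)\). A deviation of player \(i\) does not change the joint law of the initial positions and the other paths. By Lemma~\ref{lem:verif}, applied conditionally on the initial positions, \(\ba\) is a Nash equilibrium.

Let \(\mathsf h(c)\) be the entropy, relative to Wiener measure, of the law of \(B\) under the strategy \(a^c\). The constant control \(-c/2\) has cost
\[
c^2/8-e^{-1/2}c\sin(c/2)\le-c^2/8 .
\]
By Pinsker's inequality, the optimal cost is at least \(-|c|\sqrt{2\mathsf h(c)}\). Hence \(\mathsf h(c)\ge c^2/128\). The chain rule gives
\[
\cH(\rho^N|\rho^{\otimes N})=\sum_i\E\,\mathsf h(c_i)\ge\frac{N-1}{128N}\ge\frac1{256}.\qedhere
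\]
\end{proof}

Finally, we determine the scale of idiosyncratic noise at which the conclusion is lost. The counterexample uses trigger strategies, as does the ergodic example of \cite{CR}.

\begin{proposition}
Let \(\sigma=\sqrt{\delta_N}\,I\) with \(0<\delta_N\le1\), let \(\bar a\) be the corresponding mean field strategy, and put
\[
\mathcal D_N=\frac1N\sum_i\E\int_0^T|\alpha^i_t-\bar\alpha^i_t|^2\Id t .
\]
\begin{enumerate}
\item If \(\delta_N\log N\to\infty\) and \(F\) is as in Corollary~\ref{cor:main}(2), then \(\mathcal D_N\to0\) along every sequence of \(\epsilon_N\)-equilibria with \(\epsilon_N\to0\).
\item There is such an \(F\) for which, whenever \(\delta_N\log N\to0\), there are \(\epsilon_N\)-equilibria with \(\epsilon_N\to0\) and \(\mathcal D_N\ge1\).
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Here \(\frac\lambda2\mathcal D_N=\kappa h\). Since the constant in Theorem~\ref{thm:main} is polynomial in \(1/\kappa\) and \(\Theta\), we get \(\frac\lambda2\mathcal D_N\le4\epsilon_N+e^{C/\delta_N}/N\to0\).

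(2) Take \(d=1\), \(T=2\), \(\xi^i=0\), \(\nu=0\), \(A=[0,1]\), \(L=a^2/2\), and
\[
F(x,\mu)=\int\min\big(1,(z-1)_+\big)\,\mu_2(\mathrm dz).
\]
The coupling does not depend on \(x\), so it is monotone and \(\bar a=0\). Let
\[
b=2\sqrt{\delta_N\log N},\qquad\mathcal A=\Big\{\min_jX^j_1<1-b\Big\}.
\]
Let every player use the control \(1\) on \([0,1]\) and \(\one_{\mathcal A}\) on \((1,2]\). Then \(\mathcal D_N\ge1\). The Gaussian tail bound gives \(\P(\mathcal A)\le1/N\), so \(J_i(\ba)\le\frac12+o(1)\).

Suppose that player \(i\) deviates to \(\gamma\), giving the profile \(\ba'\) and the measure \(\P'\). The others end at \(1+\one_{\mathcal A}+\sqrt{\delta_N}B^{j,\ba'}_2\), so the expected coupling cost is at least \(\frac12\P'(\mathcal A)-\sqrt{2\delta_N}\). On \(\mathcal A^c\),
\[
\frac12\int_0^1\gamma_t^2\Id t\ge\int_0^1\gamma_t\Id t-\frac12\ge\frac12-b-\sqrt{\delta_N}\,|B^{i,\ba'}_1| .
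\]
Adding the two bounds gives \(J_i(\ba')\ge\frac12-b-3\sqrt{\delta_N}=\frac12-o(1)\), uniformly in \(\gamma\).
\end{proof}

\begin{thebibliography}{CDLL19}

\bibitem[Ben71]{Ben} V.~E. Bene\v s, \emph{Existence of optimal stochastic control laws}, SIAM J. Control \textbf{9} (1971).

\bibitem[Car17]{Car} P. Cardaliaguet, \emph{The convergence problem in mean field games with local coupling}, Appl. Math. Optim. \textbf{76} (2017).

\bibitem[CDLL19]{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry and P.-L. Lions, \emph{The master equation and the convergence problem in mean field games}, Ann. of Math. Stud. 201, Princeton University Press, 2019.

\bibitem[CR20]{CR} P. Cardaliaguet and C. Rainer, \emph{An example of multiple mean field limits in ergodic differential games}, NoDEA \textbf{27} (2020).

\bibitem[CD18]{CD} R. Carmona and F. Delarue, \emph{Probabilistic theory of mean field games with applications II}, Springer, 2018.

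\bibitem[CDL16]{CDL} R. Carmona, F. Delarue and D. Lacker, \emph{Mean field games with common noise}, Ann. Probab. \textbf{44} (2016).

\bibitem[CL15]{CL} R. Carmona and D. Lacker, \emph{A probabilistic weak formulation of mean field games and applications}, Ann. Appl. Probab. \textbf{25} (2015).

\bibitem[CJR25]{CJR} M. Cirant, J. Jackson and D.~F. Redaelli, \emph{A non-asymptotic approach to stochastic differential games with many players under semi-monotonicity}, preprint, 2025.

\bibitem[DLR19]{DLR1} F. Delarue, D. Lacker and K. Ramanan, \emph{From the master equation to mean field game limit theory: a central limit theorem}, Electron. J. Probab. \textbf{24} (2019).

\bibitem[DLR20]{DLR2} F. Delarue, D. Lacker and K. Ramanan, \emph{From the master equation to mean field game limit theory: large deviations and concentration of measure}, Ann. Probab. \textbf{48} (2020).

\bibitem[Dje23]{Dje} M.~F. Djete, \emph{Large population games with interactions through controls and common noise: convergence results and equivalence between open-loop and closed-loop controls}, ESAIM Control Optim. Calc. Var. \textbf{29} (2023).

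\bibitem[Fan61]{Fan} K. Fan, \emph{A generalization of Tychonoff's fixed point theorem}, Math. Ann. \textbf{142} (1961).

\bibitem[FG18]{FG} R. Ferreira and D. Gomes, \emph{Existence of weak solutions to stationary mean-field games through variational inequalities}, SIAM J. Math. Anal. \textbf{50} (2018).

\bibitem[FLP98]{FLP} D. Fudenberg, D. Levine and W. Pesendorfer, \emph{When are nonanonymous players negligible?}, J. Econom. Theory \textbf{79} (1998).

\bibitem[HZZ26]{HZZ} Z. Hao, X. Zhang and X. Zhao, \emph{Quantitative propagation of chaos and fluctuations for kinetic McKean--Vlasov SDEs with singular interaction kernels}, arXiv:2607.13379.

\bibitem[HMC06]{HMC} M. Huang, R.~P. Malham\'e and P.~E. Caines, \emph{Large population stochastic dynamic games: closed-loop McKean--Vlasov systems and the Nash certainty equivalence principle}, Commun. Inf. Syst. \textbf{6} (2006).

\bibitem[JW18]{JW} P.-E. Jabin and Z. Wang, \emph{Quantitative estimates of propagation of chaos for stochastic systems with \(W^{-1,\infty}\) kernels}, Invent. Math. \textbf{214} (2018).

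\bibitem[JM26]{JM} N. Jiang and R. Mo, \emph{Quantitative propagation of chaos for particle systems with bounded kernels and multiplicative noise}, arXiv:2604.11084.

\bibitem[JT21]{JT} B. Jourdain and A. Tse, \emph{Central limit theorem over non-linear functionals of empirical measures with applications to the mean-field fluctuation of interacting diffusions}, Electron. J. Probab. \textbf{26} (2021).

\bibitem[Lac20]{Lac20} D. Lacker, \emph{On the convergence of closed-loop Nash equilibria to the mean field game limit}, Ann. Appl. Probab. \textbf{30} (2020).

\bibitem[Lac23]{Lac23} D. Lacker, \emph{Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions}, Probab. Math. Phys. \textbf{4} (2023).

\bibitem[LLF23]{LLF} D. Lacker and L. Le Flem, \emph{Closed-loop convergence for mean field games with common noise}, Ann. Appl. Probab. \textbf{33} (2023).

\bibitem[LL07]{LL} J.-M. Lasry and P.-L. Lions, \emph{Mean field games}, Jpn. J. Math. \textbf{2} (2007).

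\bibitem[Min62]{Min} G.~J. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. \textbf{29} (1962).

\bibitem[MZ24]{MZ} C. Mou and J. Zhang, \emph{Wellposedness of second order master equations for mean field games with nonsmooth data}, Mem. Amer. Math. Soc. \textbf{302} (2024).

\bibitem[Nik24]{Nik} P. Nikolaev, \emph{Quantitative relative entropy estimates for interacting particle systems with common noise}, arXiv preprint, July 2024.

\bibitem[PP90]{PP} E. Pardoux and S. Peng, \emph{Adapted solution of a backward stochastic differential equation}, Systems Control Lett. \textbf{14} (1990).

\bibitem[PT25]{PT} D. Possama\"{\i} and L. Tangpi, \emph{Non-asymptotic convergence rates for mean-field games: weak formulation and McKean--Vlasov BSDEs}, Appl. Math. Optim. \textbf{91} (2025).

\end{thebibliography}

\end{document}
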